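\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand\proof{\par\noindent{\bf Proof:\ }}
\newcommand\qed{\hfill$\blacksquare$\medskip}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\newcommand{\Ga}{\Gamma}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\tA}{\tilde A}

\title{Exceptional Hurwitz groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
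\maketitle

\begin{abstract}
A finite group is Hurwitz if it is generated by elements of orders $2$ and $3$ whose product has order $7$. We decide, for all sufficiently large $q$ and in every characteristic, which of the simple groups $F_4(q)$, $E_6(q)$, ${}^2E_6(q)$, $E_7(q)$, $E_8(q)$ are Hurwitz. Together with work of Malle, this classifies the Hurwitz groups of exceptional Lie type up to finitely many groups. The proof compares the order of an element with the dimension of its centralizer.
\end{abstract}

\tableofcontents

\section{Introduction}

Klein's quartic curve has genus $g=3$ and $168$ automorphisms. This is as many as Hurwitz's bound $84(g-1)$ permits. The groups attaining the bound are the nontrivial finite quotients of
\[\Ga=\langle x,y,z:\ x^2=y^3=z^7=xyz=1\rangle ,\]
and they are called {\bf Hurwitz groups}. It is an old problem to decide which finite simple groups are Hurwitz; see \cite{conder}. We call a homomorphism from $\Ga$ to a group $G$ a {\bf triple} in $G$, and we also write $x,y,z$ for the images of the generators.

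Consider $G=\PGL_2$. Three conjugacy classes of dimension two and one equation in $G$ leave a three-dimensional variety of triples, so there are finitely many triples up to conjugacy. Accordingly, Macbeath \cite{macbeath} found just one Hurwitz group $\PSL_2(q)$ in each characteristic. In $G_2$ the triples have moduli, and Malle \cite{malle1} proved that $G_2(q)$ is Hurwitz for all $q\geq5$. He also settled ${}^2G_2$, ${}^3D_4$ and ${}^2F_4$ \cite{malle1,malle2}.

The five families $F_4$, $E_6$, ${}^2E_6$, $E_7$, $E_8$ have remained open. For $X=F_4,E_7,E_8$, Larsen, Lubotzky and Marion \cite{llm1} showed that $X(p^{e\ell})$ is Hurwitz for all $p>p_0$ and $\ell\geq1$, with unspecified $p_0$ and $e$, and that one may take $e=1$ on a set of primes of positive density. The case $E_6$ was left open in \cite{llm2}. Pierro \cite{pierro} found triples generating $F_4(3)$, $F_4(5)$, $F_4(7)$, $F_4(8)$, $E_6(3)$ and $E_7(2)$, and excluded some families in characteristics $2$ and $7$. The character estimates of \cite{lst} apply to exceptional groups only when the three orders are prime to $30$.

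Let $G$ be a simple algebraic group with root system $R$, and write $d(g)$ for the dimension of the centralizer of $g\in G$. The expected number of moduli of a triple is
\begin{equation}\label{delta}
\delta=\dim G-d(x)-d(y)-d(z).
\end{equation}
In his paper on Thomae's function, Reeder \cite{reeder} used Kac diagrams to show that, over $\mathbb C$, an element of order $m$ satisfies
\begin{equation}\label{thomae}
d(g)\geq |R|/m,
\end{equation}
with equality exactly for the elements he calls ell-reg. Hence $\delta\leq\rank G+|R|/42$, and a triple has moduli only if its three members come close to equality in \eqref{thomae}. The classes we take in $G$ come close to equality. In the proper subgroups of $G$ the exact minimum of $d(g)$, recalled in section \ref{proof}, shows that there are too few moduli to account for all triples in those classes. The result is as follows.

\begin{thm}\label{main}
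There is a constant $q_0$ such that the following hold for every prime power $q=p^f>q_0$.
\begin{itemize}
\item[(i)] $F_4(q)$ is Hurwitz if and only if $p$ is odd or $3\mid f$.
\item[(ii)] Each of $E_6(q)$ and ${}^2E_6(q)$ is Hurwitz if and only if $p\neq7$.
\item[(iii)] $E_7(q)$ and $E_8(q)$ are Hurwitz.
\end{itemize}
\end{thm}

Here the symbols denote the simple groups. The negative assertions are in \cite{pierro}, except for $E_6(7^{f})$ with $3\mid f$; we include the short proofs. The main content of Theorem \ref{main} is the positive assertions. We do not compute $q_0$, so finitely many groups remain undecided.

The idea of deforming a triple out of a subgroup, under control of dimensions, is that of \cite{llm1,llm2}. Those papers deform in characteristic zero and then reduce modulo $p$, which introduces $p_0$ and $e$. We deform in characteristic $p$, starting from a triple that is already rational over $\bF_q$. For $F_4$ and $E_6$ the principal starting point is Klein's group, placed in the centralizer of an ell-reg element of order three. The proof occupies sections \ref{proof} and \ref{cases}.

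\section{Applications}

\subsection{Exceptional groups of Lie type}

By \cite{malle1,malle2}, the groups $G_2(q)$ for $q\geq5$ and ${}^2G_2(q)$ for $q\geq27$ are Hurwitz, ${}^3D_4(q)$ is Hurwitz if and only if $3\nmid q$ and $q\neq4$, and ${}^2F_4(2^f)'$ is Hurwitz if and only if $3\mid f$. The Suzuki groups have order prime to $3$. Theorem \ref{main} therefore gives:

\begin{cor}
With finitely many exceptions, a simple group of exceptional Lie type is Hurwitz if and only if it is not one of
\[{}^2B_2(2^f),\quad {}^3D_4(3^f),\quad E_6(7^f),\quad {}^2E_6(7^f),\quad\text{or}\quad {}^2F_4(2^f),\ F_4(2^f)\ \text{ with }3\nmid f.\]
\end{cor}

\subsection{Hurwitz curves}

Let $S$ be one of the Hurwitz groups in Theorem \ref{main}. The proof gives at least $(1-o(1))q^{\dim G+2}$ generating triples, while $|\mathrm{Aut}\,S|=O(q^{\dim G}\log q)$. Triples with different kernels give non-isomorphic curves, because $\Ga$ is a maximal Fuchsian group. Hence at least $cq^2/\log q$ Hurwitz curves have automorphism group $S$, for an absolute constant $c>0$. For $\PSL_2(q)$ there are at most three \cite{macbeath}.

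\subsection{Saturation}

In the language of \cite{llm1,llm2}, Theorem \ref{main} shows that $\Ga$ is saturated with finite quotients of type $E_6$, and that $e=1$ works for all four types. Our triples for $E_6$ lie in the simply connected group. So for $p\ne7$ and $q>q_0$ the perfect central extensions of $E_6(q)$ and ${}^2E_6(q)$ are Hurwitz as well.

\section{Proof of Theorem 1}\label{proof}

Let $k=\overline\bF_p$, and let $G$ be a simple algebraic group over $k$ with Lie algebra $\fg$. Let $F$ be a Frobenius map defining $G$ over $\bF_q$. The phrase ``$q$ is large'' means that $q$ exceeds a constant independent of $p$.

The group $\Ga$ is perfect, and it is normally generated by each of $x,y,z$. In particular it maps trivially to every solvable group and to every finite group of order prime to $7$.

We take dimensions of unipotent classes from \cite{ls-unip} and Jordan blocks from \cite{lawther-jordan}. We take maximal subgroups of positive dimension, and their composition factors on $\fg$, from \cite{ls-max}.

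\subsection{Kac diagrams}

Let $m\neq p$ be prime. As over $\mathbb C$, an element $g$ of order $m$ in an adjoint group has Kac coordinates $s_i\geq0$ with $\sum c_is_i=m$, where the $c_i$ are the labels of the affine diagram \cite{serre}. The roots trivial on $g$ form the subsystem whose base is the set of nodes with $s_i=0$. In particular \eqref{thomae} holds. We need two consequences.

\begin{itemize}
\item[(K1)] The labels for $F_4$ are $1\,2\,3\Rightarrow4\,2$, and the last two nodes are short. If $g$ has order $7$ and no short root is trivial on $g$, then its diagram must be $1\,0\,0\Rightarrow1\,1$, so $d(g)=10$.
\item[(K2)] In adjoint $E_6$, an involution has $d\in\{38,46\}$, and an element of order $3$ has $d\in\{24,28,30,36,46\}$. The value $24$ belongs to the ell-reg class, with connected centralizer $A_2^3$.
\end{itemize}

We also need the exact minimum $d_m(X)$ of $d(g)$ over the solutions of $g^m=1$ in an adjoint simple group $X$. Lawther \cite{lawther} proved that it is independent of the characteristic, even when $p\mid m$. Over $\mathbb C$ it is attained at a principal element, by a theorem of Serre (see \cite{npp}). Thus
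\[d_m(X)=\sum_{a}\bigl(2\lceil a/m\rceil-1\bigr),\]
where $a$ runs over the degrees of the Weyl group. The number \eqref{delta} for a triple in $X$ is therefore at most
\[\delta(X)=2\sum_a\bigl(a+1-\lceil a/2\rceil-\lceil a/3\rceil-\lceil a/7\rceil\bigr).\]
If $\rank X\leq8$, the summand is $1$ for $a\in\{6,12,14,18,20,24,30\}$, and it is $0$ for the other degrees that occur. The values of $\delta(X)$ are listed in the Appendix. They give
\begin{equation}\label{rankbound}
\delta(X)\leq\rank X\quad\text{if }\rank X\leq 8\text{ and }X\neq E_7,E_8.
\end{equation}

\subsection{Varieties of triples}

For conjugacy classes $C=(C_1,C_2,C_3)$ in $G$, let $X_C$ be the fibre over $1$ of the product map $C_1\times C_2\times C_3\to G$, and put $\delta(C)=\sum\dim C_i-2\dim G$. This agrees with \eqref{delta}. For a $\Ga$-module $V$ put
\[e(V)=\dim V-\dim V^x-\dim V^y-\dim V^z.\]
Then $e(V)$ is at least the sum of the values of $e$ on the composition factors of $V$. Scott's inequality \cite{scott} says that
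\begin{equation}\label{scott}
e(V)\geq-\dim V^\Ga-\dim (V^*)^\Ga .
\end{equation}

Call a point of $X_C$ {\bf smooth} if the group it generates fixes no nonzero vector in $\fg^*$. Call it {\bf irreducible} if this group lies in no proper parabolic subgroup. A triple with no trivial composition factor on $\fg$ has both properties, since $\Ga$ is perfect.

\begin{lemma}\label{basic}
\begin{itemize}
\item[(a)] Every component of $X_C$ has dimension at least $\dim G+\delta(C)$. At a smooth point the product map is smooth, so the point lies on just one component, which has exactly this dimension.
\item[(b)] If $G$ is simply connected, a point generating a dense subgroup is smooth.
\item[(c)] If $M\leq G$ is a closed connected subgroup with Lie algebra $\fm$, then for $g\in M$ we have
\[\dim g^G\geq\dim g^M+\dim(\Ad g-1)(\fg/\fm).\]
Hence for a triple in $M$, the values of $\delta$ computed in $G$ and in $M$ satisfy $\delta_G\geq\delta_M+e(\fg/\fm)$.
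\end{itemize}
\end{lemma}
\proof
The tangent space to $g^G$ at $g$, translated to the identity, contains $(\Ad g-1)\fg$. It also contains the tangent space to $g^M$, which lies in $\fm$. This proves (c). It also shows that a functional vanishing on the image of the differential of the product map is fixed by $x$, $y$ and $z$, which proves (a).

For (b), a $G$-invariant functional vanishes on the root vectors $e_\alpha$. It also vanishes on $(u_\alpha(1)-1)e_{-\alpha}=h_\alpha-e_\alpha$, and the $e_\alpha$ and $h_\alpha$ span $\fg$.
\qed

By (a), a smooth triple with finite centralizer has $\delta\geq0$. Those with $\delta=0$ form finitely many orbits, so for a fixed $p$ they generate only finitely many groups. We refer to this fact as {\it rigidity}.

We will also use the following remark. If $M\leq G$ is connected, semisimple and $F$-stable, and $q$ is large, then
\begin{equation}\label{same}
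\text{$(M^F)'$ and $M$ have the same invariant subspaces in $\fg$.}
\end{equation}
We need this only for three fixed subgroups defined over $\bz$. For these, the stabilizer in $M$ of a subspace is defined by equations of bounded degree. If it is a proper subgroup, it contains only $O(q^{\dim M-1})$ points of $M^F$.

\subsection{Preliminary reductions}

From now on $G$ has type $F_4$, $E_6$, $E_7$ or $E_8$, and the classes $C_i$ have orders $2,3,7$. Let $Y$ be a component of $X_C$. Its generic point is a triple over an algebraically closed extension of $k$. The Zariski closure $H$ of the image of this triple is the {\bf generic group} of $Y$.

\begin{lemma}\label{generic}
Suppose that $\delta(C)>0$ and that $Y$ contains an irreducible triple $\rho_0$. Then $H$ is infinite and lies in no proper parabolic subgroup. After conjugation, $H$ is defined over $k$ and contains $\rho_0(\Ga)$.

Let $X_1,\dots,X_s$ be the simple factors of $H^\circ$ of rank at least two, and put $n=\rank H-\sum\rank X_i$. Then $H$ acts on each $X_i$ by inner automorphisms. If $\delta_i\leq\delta(X_i)$ is the value of $\delta$ for the generic triple in the adjoint group of $X_i$, then
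\begin{equation}\label{bound}
\delta(C)\leq n+\delta_1+\dots+\delta_s.
\end{equation}
In types $F_4$ and $E_6$ the term $n$ may be omitted.
\end{lemma}
\proof
Lying in a parabolic subgroup of a given type is a closed condition. So the generic triple is irreducible, and $H^\circ$ is reductive. We use two theorems of Martin \cite[Theorems 10.3 and 1.1]{martin}: an irreducible subgroup is conjugate to one defined over $k$, and the morphism $H^3/\!/H\to G^3/\!/G$ is finite.

Conjugate $H$ so that it is defined over $k$. Let $Z\subset H^3$ be the closure over $k$ of the $H^\circ$-orbit of the generic triple. Then $Y\subset\overline{G\cdot Z}$, so
\[\delta(C)\leq\dim Y-\dim G\leq\dim Z-\dim H.\]
In particular $H$ is infinite. By finiteness, the image of $Z$ in $G^3/\!/G$ is closed, so it contains the image of $\rho_0$. The fibre of $G^3\to G^3/\!/G$ through an irreducible triple is a single orbit. Hence a conjugate of $\rho_0$ lies in $H$.

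Since $s\leq4$, the group $\Ga$ normalizes each $X_i$. It acts by inner automorphisms, because the outer automorphism group is solvable. Put $H'=H/X_1\cdots X_s$. The map $H\to H'\times\prod X_i^{\mathrm{ad}}$ has finite kernel, so we may bound the projections of $Z$ separately.

In $X_i^{\mathrm{ad}}$ the generic triple is dense. Lift it to the simply connected cover, keeping the product equal to $1$. Lemma \ref{basic}(a),(b) shows that this projection has dimension at most $\dim X_i+\delta_i$.

The identity component of $H'$ is the product of a torus and $t$ groups of type $A_1$, so $\dim H'=n+2t$. An automorphism of order dividing $2$ or $3$ fixes a subgroup of dimension at least $t$ in $A_1^t$. Indeed a stable factor contributes at least $1$, and a cycle of two or three factors contributes $3$. The triple is determined by $x$ and $y$, so the projection to $H'$ has dimension at most $2(\dim H'-t)=\dim H'+n$. This proves \eqref{bound}.

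In types $F_4$ and $E_6$ the Weyl group has order prime to $7$. So $\Ga$ centralizes the connected centre of $H^\circ$, and this torus is trivial by irreducibility. There are at most six factors $A_1$, so each is normalized by $\Ga$ and can be treated like the $X_i$. Since $\delta(A_1)=0$, they contribute nothing.
\qed

\begin{lemma}\label{proper}
In Lemma \ref{generic}, suppose that $H\neq G$.
\begin{itemize}
\item[(a)] If $G=F_4$, then $\delta(C)\leq2$.
\item[(b)] If $G=E_6$, then $\delta(C)\leq2$ or $H=F_4$.
\item[(c)] If $G=E_7$ or $E_8$, then $\delta(C)\leq\rank H$, unless $G=E_8$ and $H$ has a factor $E_7$. In that case $\delta(C)\leq9$.
\end{itemize}
\end{lemma}
\proof
Part (c) follows from \eqref{rankbound} and \eqref{bound}.

A proper reductive subgroup of $F_4$ has at most one factor with $\delta(X)>0$, since $G_2G_2$ is not a subgroup of maximal rank. Such a factor has $\delta(X)=2$. This proves (a).

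In $E_6$, the group $H$ lies in a maximal subgroup of positive dimension. The component group of that subgroup has order prime to $7$. So $H$ lies in one of
\[F_4,\quad A_1A_5,\quad A_2^3,\quad D_4T_2,\quad T_6,\quad C_4,\quad A_2G_2,\quad G_2,\quad A_2.\]
Proper subgroups of $F_4$ have just been treated. A simple group with $\delta(X)>0$ has no nontrivial projective representation of dimension less than $6$, and one with $\delta(X)>2$ has none of dimension less than $12$. So in the other cases too, $H$ has at most one factor with $\delta(X)>0$, and this factor has $\delta(X)=2$.
\qed

The next lemma passes to finite groups. Its proof follows a familiar pattern; compare \cite{bggt}. Let $S$ be the simple group $(G_{\mathrm{ad}}^F)'$.

\begin{lemma}\label{count}
Suppose that $Y$ is $F$-stable with generic group $G$, and let $D=\dim Y$. Then $(1+O(q^{-1/2}))q^D$ points of $Y^F$ generate $S$ modulo the centre. The implied constant is absolute.
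\end{lemma}
\proof
Conjugacy classes are the orbits of an action defined over $\bz$. So $Y$ has bounded complexity: it is defined by boundedly many equations and inequations of bounded degree. By Lang--Weil \cite{lw}, $|Y^F|=(1+O(q^{-1/2}))q^D$. A constructible subset of bounded complexity that misses the generic point contains $O(q^{D-1})$ of these points.

By Larsen and Pink \cite[Theorem 0.5]{lp}, there is a constructible family over $\bz$ of proper closed subgroups of $G_{\mathrm{ad}}$ with the following property. A finite subgroup contained in no member lies between $(G_{\mathrm{ad}}^{F'})'$ and $G_{\mathrm{ad}}^{F'}$, for some Steinberg endomorphism $F'$. The triples lying in a member form a constructible set that misses the generic point of $Y$. Discard them. Each remaining point of $Y^F$ generates a group $S'=(G_{\mathrm{ad}}^{F'})'\leq S$.

Let $V$ be the irreducible module whose highest weight is the highest root, and let $N=(\dim V)^2$. For $w\in\Ga$, let $t_w$ be the function on $Y$ given by the trace of $w$ on $V$. We claim that $t_w$ is nonconstant for some word $w$ of length at most $2N+1$.

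At the generic point, words of length at most $N$ span $\End V$. Choose a basis among them. If all the traces in question were constant, the trace form would show that the $k$-span of this basis is stable under $\Ga$. The image of $\Ga$ would then be a finitely generated linear group over $\overline\bF_p$, hence finite. This contradicts density, and proves the claim.

Proper subfields of $\bF_q$ contain $O(q^{1/2})$ elements in all. So we may discard the $O(q^{D-1/2})$ points at which $t_w$ lies in one of them.

Let $\bF_{q'}$ be the field of definition of $S'$, where we assign $\bF_{q'}$ to ${}^2E_6(q')$ and ${}^2F_4(q')$. The traces of $S'$ on $V$ lie in $\bF_{q'}$. At the remaining points, therefore, $q'$ is a power of $q$. Comparing group orders, we find that either $S'=S$, or $S'={}^2F_4(q)$ with $q=2^{2j+1}$.

In the last case $t'_w=t_w^{2^j}$, where $t'_w$ is the trace on the other $26$-dimensional module. Both functions have bounded degree and $t_w$ is nonconstant. So for large $j$ this equation does not hold identically on $Y$. It has degree $O(q^{1/2})$, so it holds at $O(q^{D-1/2})$ points of $Y^F$.
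\qed

{\bf Definition.} A {\bf seed} is an irreducible triple $\rho_0\in X_C$ such that $F\rho_0$ is conjugate to $\rho_0$, and $\rho_0$ lies on only one component $Y$ of $X_C$.

\medskip
Components are stable under conjugation, so the component $Y$ through a seed is $F$-stable. By Lemma \ref{count}, it suffices in each positive case of Theorem \ref{main} to find a seed for which $H=G$. For large $q$ we then obtain a triple generating $S$ {\it in the same classes as the seed}. It can be used to build a seed in a larger group.

\section{The exceptional groups}\label{cases}

\subsection{Small groups}\label{small}

We begin with the triples from which the seeds are made.

\medskip
{\bf Klein's group.} Let $p\neq7$, and fix a triple generating $L=\SL_3(2)$. Let $V$ be an irreducible three-dimensional module for $L$ over $k$. Then $z$ has eigenvalues $\zeta,\zeta^2,\zeta^4$ on $V$, where $\zeta$ is a primitive seventh root of unity, and $V$ is free over $\langle y\rangle$. The element $x$ has trace $-1$ if $p\neq2$, and it is a transvection if $p=2$.

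There are subgroups $A_2\tA_2<F_4$ and $A_2^3<E_6$. The first lies in the second, with $\tA_2$ diagonal in two factors. Embed $L$ in $A_2\tA_2$ by $(V^*,V)$, and call the resulting triple $\kappa$. As modules for $L$, we have
\begin{align*}
\mathfrak e_6/\mathrm{Lie}(A_2^3)&=(V^*\otimes V\otimes V)\oplus(\text{its dual}),\\
V_{27}&=(V\otimes V)\oplus(V^*\otimes V^*)\oplus(V\otimes V^*),\\
\mathfrak f_4/\mathrm{Lie}(A_2\tA_2)&=(V^*\otimes S^2V)\oplus(\text{its dual})\qquad(p\neq2).
\end{align*}
Counting eigenvalues gives the centralizer dimensions of $\kappa$:
\begin{equation}\label{kappa}
\begin{array}{l|ccc|c}
&d(x)&d(y)&d(z)&\delta\\ \hline
F_4\ (p\neq2,7)&24&16&10&2\\
E_6\ (p\neq7)&38&24&12&4
\end{array}
\end{equation}
Two unipotent cases need comment. For $p=3$, the element $y$ is regular in the subgroup and acts freely on the displayed quotient, so Lemma \ref{basic}(c) and the minimum $d_3$ give the stated value. For $p=2$, the element $x$ lies in the class $3A_1$ of $E_6$, which has dimension $40$.

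On $V_{27}$, the eigenvalue $1$ of $z$ has multiplicity $3$, and each other seventh root of unity has multiplicity $4$. In particular, no short root of $F_4$ is trivial on $z$.

\medskip
{\bf The group $G_2(q)$.} For large $q$, choose a generating triple \cite{malle1}. We claim that $\delta=2$, so that $(d(x),d(y),d(z))=(6,4,2)$.

The triple is smooth and class dimensions are even, so the alternative is $\delta=0$. For $p=2,3,7$ rigidity excludes this. For other $p$ it forces $d(z)=4$. Then $z$ has two repeated eigenvalues on the seven-dimensional module $V_7$, and
\[e(\End V_7)\leq49-25-17-11=-4.\]
This contradicts \eqref{scott}, and proves the claim.

Consequently, for odd $p$ the module $V_7$ is free over $\langle z\rangle$, the element $x$ has trace $-1$, and over $\langle y\rangle$ the module is the sum of a free module and a trivial line. For $p=2$, the six-dimensional module $V_6$ is free over $\langle x\rangle$ and over $\langle y\rangle$, and $z$ has each primitive seventh root of unity as an eigenvalue.

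\medskip
{\bf The group $\PSp_6(q)$.} For odd $q\geq5$ this group is Hurwitz, by a theorem of Tamburini and Vsemirnov \cite{tv}. A generating triple is smooth, so $d(x)+d(y)+d(z)\leq21$. Since $d(y)\geq7$ and $d(z)\geq3$, the element $x$ lifts to a square root of $-1$. Hence $d(x)=9$ and $d(y)\leq9$.

Two elements with quadratic minimal polynomials cannot generate an irreducible group in dimension six. This excludes $d(y)=9$, so the natural module is free over the lift of $\langle y\rangle$ of order three. Finally $\delta\geq0$, and rigidity gives $\delta=2$ when $p=3$ and $q$ is large.

\subsection{Type $F_4$}

{\bf Case 1: $p\neq2,7$.} Let $C$ consist of the classes of $\kappa$. We first show that {\it every} triple in $X_C$ is irreducible.

Otherwise we may project a triple to the derived group of a maximal Levi subgroup. This does not change the classes of $x$ and $z$. Since $\SL_2$ has no noncentral involution, $\Ga$ maps trivially to any factor $\SL_2$. So the projected triple lies in $B_3$ or in $C_3=\Sp_6$. The first is impossible, because a short root is trivial on the maximal torus of $B_3$.

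Let $W$ be the natural module of $\Sp_6$. Its weights are short roots of $F_4$, so $z$ fixes no vector in $W$. The $26$-dimensional character of $F_4$ restricts to $2W+\Lambda^2W-1$, and it takes the value $2$ at $x$. As $x$ is not central, it follows that $-1$ has multiplicity exactly $2$ as an eigenvalue of $x$ on $W$.

On each composition factor of $W$, the element $x$ is nontrivial and has determinant $1$. Hence $W$ is irreducible. But then $e(S^2W)\leq21-13-7-3<0$, contrary to \eqref{scott}.

Next we find the triples in $X_C$ that are not smooth. Since $\fg\cong\fg^*$, such a triple fixes a nonzero element of $\fg$, and it fixes both Jordan components of that element. The stabilizer of a nonzero nilpotent element lies in a proper parabolic subgroup \cite{kempf}. So the triple fixes a semisimple element $v\neq0$.

The triple lies in the connected centralizer of $v$, because the Weyl group has order prime to $7$. By irreducibility, the roots vanishing on $v$ form a subsystem of rank four, and its index in the root lattice is divisible by $p$. Thus $p=3$ and the subsystem is $A_2\tA_2$. The triple is then irreducible in both factors $\SL_3$. It is smooth there, by Schur's lemma and the perfectness of $\Ga$. Since $\delta(A_2)=0$, such triples form finitely many orbits.

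The non-smooth locus therefore has dimension at most $52$, while every component of $X_C$ has dimension at least $54$. So $X_C$ is a local complete intersection of dimension $54$ that is regular in codimension one. By Serre's criterion it is normal, and its components are disjoint.

Frobenius either fixes the $L$-module $V$ or replaces it by $V^*$. The element $-1$ of the Weyl group induces duality on both factors of $A_2\tA_2$. Hence $F\kappa$ is conjugate to $\kappa$, and $\kappa$ is a seed.

Suppose that $H\neq G$. By \cite{ls-max} and the perfectness of $\Ga$, the group $H$ lies in one of
\[A_2\tA_2,\qquad A_1,\qquad A_1C_3,\qquad A_1G_2,\qquad B_4.\]
The first two are excluded by Lemma \ref{generic}, since $\delta(C)=2$. For the others we use the fact that $H$ contains a conjugate of $L$.

As $p\neq7$, the group $L$ maps trivially to $\PGL_2$. In $A_1C_3$ or $A_1G_2$ it would therefore be centralized by $A_1$, contrary to irreducibility.

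Finally, consider the minimal irreducible module of $F_4$. The composition factors of $L$ on it are $V$, $V^*$, two of dimension $6$, and one of dimension $8$ (or $7$ if $p=3$). The subgroup $B_4$ has a self-dual composition factor of dimension $9$, and no such module can be made from these. Thus $H=G$.

\medskip
{\bf Case 2: $p=7$.} Take the triple generating $\PSL_2(7)\times G_2(q)$ in $M=A_1G_2$. It has no trivial composition factor on $\fg$, so it is a seed. Here $\fg/\fm=V_5\otimes V_7$, where $V_5$ is the five-dimensional module for $A_1$, and
\[e(\fg/\fm)=35-17-11-5=2.\]
Lemma \ref{basic}(c) gives $\delta\geq0+2+2=4$, so $H=G$ by Lemma \ref{proper}(a). Since $\delta(F_4)=4$, we again have $d(x)=24$ and $d(y)=16$.

\medskip
{\bf Case 3: $p=2$.} Now $\fg$ has two composition factors of dimension $26$. Their nonzero weights are the short roots and the long roots, respectively. On each factor, an involution fixes at least $14$ dimensions and an element of order three fixes at least $8$.

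Suppose that a triple is irreducible on both factors. By \eqref{scott}, $z$ fixes at most $4$ dimensions in each. On the other hand, \eqref{thomae} gives $d(z)\geq48/7$, and $d(z)$ is even. So $d(z)=8$, and on each factor the three fixed spaces have dimensions exactly $14$, $8$, $4$. This puts $x$ in the class $A_1\tA_1$, which has $d(x)=24$. Also $d(y)=16$, so $\delta=4$.

If $3\mid f$, apply this to a triple generating ${}^2F_4(8)<F_4(q)$, which exists by \cite{malle2}. It is a seed with $\delta=4$, so $H=G$.

If $3\nmid f$ and $z\in F_4(q)$, then $z$ is conjugate to $z^q$ and to $z^{-1}$, hence to all its nontrivial powers. The codimension of its fixed space is then divisible by $6$. Since $26-4=22$ is not, $F_4(q)$ has no generating triple.

This proves Theorem \ref{main}(i).

\subsection{Types $E_6$ and ${}^2E_6$}

Let $p\neq7$, let $G$ be simply connected, and let $C$ consist of the classes of $\kappa$. Then $\delta(C)=4$ by \eqref{kappa}. Both the split and the twisted Frobenius fix the subgroup $F_4(q)$ pointwise, so one seed serves for both.

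\medskip
{\bf Case 1: $p\neq2,7$.} Take a triple generating $F_4(q)$ in the classes of $\kappa$, as obtained above. It is irreducible, since $F_4(q)$ embeds in no proper Levi subgroup.

Let $\sigma$ be the graph automorphism. Then $\fg=\mathfrak f_4\oplus U$, where $U$ is the $(-1)$-eigenspace of $\sigma$. The module $\mathfrak f_4$ is irreducible. The module $U$ is spanned by vectors of nonzero weight and by the elements
\[h_\alpha-h_{\sigma\alpha}=[e_\alpha+e_{\sigma\alpha},\,e_{-\alpha}-e_{-\sigma\alpha}].\]
So $F_4$ has no nonzero invariant functional on $\fg$. By \eqref{same} the triple is smooth, and hence it is a seed.

\medskip
{\bf Case 2: $p=2$.} Take $\kappa$ itself, which lies in $F_4(2)$. We have $V\otimes V^*=k\oplus\fsl_3$, with $\fsl_3$ irreducible. Hence $V^*\otimes V\otimes V=V\oplus(V\otimes\fsl_3)$ has no invariants, and neither does its dual. So $\kappa$ is smooth.

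For irreducibility we use the following fact \cite[Corollary 3.21]{bmr}. If $M$ is the connected centralizer of an element of order prime to $p$, then a subgroup of $M$ is $G$-completely reducible if and only if it is $M$-completely reducible. A smooth triple lies in no proper Levi subgroup, since such a subgroup fixes a nonzero functional on $\fg$. Consequently,
\begin{equation}\label{cr}
\text{a smooth triple that is irreducible in $M$ is irreducible in $G$.}
\end{equation}
Applying this to $M=A_2^3$, we see that $\kappa$ is a seed.

\medskip
In both cases, Lemma \ref{proper}(b) shows that $H=G$ or $H=F_4$. Suppose that $H=F_4$. Since $z$ fixes only three dimensions in $V_{27}$, no short root of $H$ is trivial on $z$. By (K1), the centralizer of $z$ in $H$ has dimension $10$. Lemma \ref{generic} now gives $4\leq52-24-16-10=2$, a contradiction. So $H=G$.

\medskip
{\bf Case 3: $p=7$.} Consider a generating triple of the simple group, viewed in the adjoint group. It is smooth, so for large $q$ rigidity gives $\delta>0$. Since $d(z)\geq12$, (K2) forces $d(x)=38$ and $d(y)=24$.

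Then $x$, $y$, $z$ lift to elements of orders $2$, $3$, $7$ in the simply connected group. After multiplying $y$ by a central element, we may assume that their product is $1$. On $V_{27}$, the element $x$ fixes $15$ dimensions and $y$ fixes $9$. The element $z$ has Jordan blocks of size at most $7$, so it fixes at least $4$ dimensions. Thus $e(V_{27})<0$, contrary to \eqref{scott}.

This proves Theorem \ref{main}(ii).

\subsection{Types $E_7$ and $E_8$}

{\bf Case 1: $p$ odd.} Let $G$ be adjoint. We use the maximal subgroups
\[M=G_2\times\PSp_6<E_7,\qquad M=G_2\times F_4<E_8.\]
Combine the triple generating $G_2(q)$ with the triple generating $\PSp_6(q)$ or $F_4(q)$ found above. The two simple groups are not isomorphic, so the resulting triple generates $(M^F)'$.

The module $\fg/\fm$ has the composition factors of $V_7\otimes U$, where $U$ is the Weyl module of dimension $u=14$ or $26$ for the second factor. There is no trivial composition factor on $\fg$, so we have a seed.

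In both cases $x$ has Brauer trace $2$ on $U$. If $p\neq3$, then $y$ has Brauer trace $-1$ on $U$. As $V_7$ is free over $\langle z\rangle$, for $p\ne3$ we get
\[e(\fg/\fm)=7u-\frac{7u-2}{2}-\frac{7u-2}{3}-u=\frac{u+10}{6}.\]
This is $4$ for $E_7$ and $6$ for $E_8$.

If $p=3$, then $U$ has a trivial composition factor and a factor $U'$ of dimension $u-1$. The latter is a subquotient of the exterior square of the natural module of $\Sp_6$, or of $V_{27}$. These are free over $\langle y\rangle$, of ranks $5$ and $9$ respectively. So $y$ has at most $5$, respectively $9$, Jordan blocks on $U'$. Its fixed space on $\fg/\fm$ therefore has dimension at most
\[2\cdot13+5+3=34\quad(E_7),\qquad\qquad 2\cdot25+9+3=62\quad(E_8).\]
Hence $e(\fg/\fm)\geq2$ for $E_7$ and $e(\fg/\fm)\geq4$ for $E_8$.

Recall that the triple in $\PSp_6$ has $\delta\geq0$, with $\delta=2$ when $p=3$, and that the triple in $F_4$ has $\delta\geq2$. For every odd $p$, Lemma \ref{basic}(c) now gives
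\[\delta(C)\geq6\quad(E_7),\qquad\qquad\delta(C)\geq8\quad(E_8).\]
In both cases $\delta(C)>\rank M$.

Suppose that $H\neq G$. By Lemma \ref{generic} we may assume that $H$ contains $(M^F)'$. Its Lie algebra $\fh$ is a nonzero proper subspace of the irreducible module $\fg$. By \eqref{same}, the stabilizer of $\fh$ is a proper subgroup containing both $M$ and $H$. As $M$ is maximal, we get $H\leq M$. Then Lemma \ref{proper}(c) gives $\delta(C)\leq\rank M$, a contradiction.

\medskip
{\bf Case 2: $p=2$, type $E_7$.} Let $G$ be simply connected, and let $M=A_2A_5$. This is the centralizer of an element of order three. Take the triple generating $L\times G_2(q)$, acting on $V$ and $V_6$. Then
\[\fg=\fsl_3\oplus\fsl_6\oplus(V\otimes\Lambda^2V_6)\oplus(V\otimes\Lambda^2V_6)^*.\]
Schur's lemma and the perfectness of $\Ga$ show that the first two summands have no invariant functionals. On the last two, every composition factor for $L$ is nontrivial. So the triple is smooth, and by \eqref{cr} it is a seed.

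The element $x$ is a product of one root element in $A_2$ and three commuting root elements in $A_5$. In Bourbaki's numbering their roots may be taken to be $\alpha_1,\alpha_2,\alpha_5,\alpha_7$. So $x$ lies in the class $4A_1$, and $d(x)=63$. Counting eigenvalues gives
\[d(y)=2+11+2\cdot15=43,\qquad d(z)=2+5+2\cdot6=19.\]
Hence $\delta(C)=8$, and $H=G$ by Lemma \ref{proper}(c).

\medskip
{\bf Case 3: $p=2$, type $E_8$.} Let $M=A_2E_6$. Combine the triple generating $L$ with a triple generating the simply connected group $E_6(q)$ in the classes of $\kappa$. We have
\[\fg=\fsl_3\oplus\mathfrak e_6\oplus(V\otimes V_{27})\oplus(V\otimes V_{27})^*.\]
There is no trivial composition factor, so this triple is a seed.

The element $x$ is a product of root elements for $\alpha_1,\alpha_4,\alpha_6,\alpha_8$. So it lies in the class $4A_1$, and $d(x)=120$. Using the eigenvalues of $z$ on $V_{27}$ from section \ref{small}, we find
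\[d(y)=2+24+2\cdot27=80,\qquad d(z)=2+12+2\cdot12=38.\]
Hence $\delta(C)=10$, and $H=G$ by Lemma \ref{proper}(c).

This proves (iii), and completes the proof of Theorem \ref{main}. \qed

\section{Appendix: Minimal centralizers and moduli}

The first table lists $\delta(X)$ for the simple groups of rank at most eight. Type $C_n$ has the same values as type $B_n$.
\[
\begin{array}{c|l}
\delta(X)&X\\ \hline
0&A_1,\ A_2,\ A_3,\ A_4,\ B_2\\
2&A_5,\ A_6,\ A_7,\ A_8,\ B_3,\ B_4,\ B_5,\ D_4,\ D_5,\ G_2\\
4&B_6,\ D_6,\ D_7,\ F_4,\ E_6\\
6&B_7,\ B_8,\ D_8\\
8&E_7\\
12&E_8
\end{array}
\]
The second table gives the minimal centralizer dimensions used above. A star marks equality in \eqref{thomae}, that is, an ell-reg class.
\[
\begin{array}{c|c|ccc}
X&\dim X&d_2&d_3&d_7\\ \hline
G_2&14&6^*&4^*&2\\
C_3&21&9^*&7&3\\
F_4&52&24^*&16^*&8\\
E_6&78&38&24^*&12\\
E_7&133&63^*&43&19\\
E_8&248&120^*&80^*&36
\end{array}
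\]

\end{document}
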